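\documentclass[11pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\bl}{bl}
\DeclareMathOperator{\Flt}{Flt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\claim}[2]{\medskip\noindent\emph{Claim #1: #2}\smallskip}

\title{The Length of a Shortest Lattice Basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for any norm on $\R^n$, every lattice has a basis whose vectors exceed the covering radius by a factor of at most $O(\log^{16}n)$. The classical factor is $n$, or $\sqrt n$ for the Euclidean norm. We also prove that every convex body of lattice width at least $Cn\log^{14}n$ contains a unimodular copy of the standard cross-polytope, and therefore of the standard simplex. This answers, up to the logarithmic factor, two questions of Averkov, Hofscheier and Nill on generalized flatness constants.
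\end{abstract}

\maketitle

\section{Introduction}

It has long been known in the geometry of numbers that short independent vectors of a lattice need not form a basis, and that turning them into a basis makes them longer. Let $L\subset\R^n$ be a lattice and $K$ an origin-symmetric convex body. The \emph{covering radius} $\mu(L,K)$ is the least $t$ with $L+tK=\R^n$, and the \emph{basis length} $\bl(L,K)$ is the least $t$ such that $tK$ contains a basis of $L$. The last successive minimum is at most $2\mu(L,K)$, and a lemma of Mahler (see \cite[Chapter V]{Cas}) then gives
\[\bl(L,K)\le n\,\mu(L,K)\qquad(n\ge2).\]
For the Euclidean ball the factor $n$ improves to $O(\sqrt n)$. If one compares with the last successive minimum, such a loss cannot be avoided, as the lattice $\Z^n+\Z(\frac12,\dots,\frac12)$ shows.

The same loss appears in transference theorems. Write $L^*$ for the dual lattice, $\lambda_1$ for the length of a shortest nonzero vector, and $\bl(L)$ for the Euclidean basis length. Improving on Lagarias, Lenstra and Schnorr \cite{LLS}, Banaszczyk \cite{Ban} showed that $L$ has $n$ independent vectors of length at most $n/\lambda_1(L^*)$, and Cai \cite{Cai} found a generating set of length $O(n)/\lambda_1(L^*)$. For bases these results only give $\bl(L)\lambda_1(L^*)=O(n^{3/2})$. Bases of optimal length have been built for special families of random lattices \cite{AP}, but we know of no better general bound.

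There is also an affine form of the problem. The \emph{lattice width} of a convex body $K$ is the minimum of $\max_{x,y\in K}\ip{u}{x-y}$ over nonzero $u\in\Z^n$. Averkov, Hofscheier and Nill \cite{AHN} define $\Flt_n(X)$ to be the supremum of the lattice widths of convex bodies that contain no set $UX+v$ with $U\in GL_n(\Z)$ and $v\in\Z^n$. Allowing $v\in\R^n$ gives $\Flt_n^{\R}(X)$. For $X=\{0\}$ one recovers the usual flatness constant $\Flt(n)$. Let $\Delta_n=\conv(0,e_1,\dots,e_n)$ and $\Diamond_n=\conv(\pm e_1,\dots,\pm e_n)$. They prove that $\Flt_n(m\Delta_n)\le 2mn\Flt(n)$, and they ask for the orders of $\Flt_n(m\Delta_n)$, $\Flt_n^\R(m\Delta_n)$ and $\Flt_n^\R(m\Diamond_n)$ \cite[Questions 6 and 7]{AHN}. The planar case was treated in \cite{CHH}. Even with the recent linear bound on $\Flt(n)$ \cite{WX}, their upper bound is of order $mn^2$.

In this paper we show that the polynomial loss can be removed in all three settings. Throughout, $C$ and $c$ denote positive absolute constants.

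\begin{theorem}\label{thm:cover}
For $n\ge2$, every lattice $L\subset\R^n$ and every origin-symmetric convex body $K$ satisfy
\[\bl(L,K)\le C\log^{16}n\cdot\mu(L,K).\]
\end{theorem}

\begin{theorem}\label{thm:flat}
For all integers $n\ge2$ and $m\ge1$,
\[cmn\le\Flt_n^\R(m\Delta_n)\le\Flt_n(m\Diamond_n)\le Cmn\log^{14}n.\]
\end{theorem}

Note that $\Flt_n(m\Delta_n)$ and $\Flt_n^\R(m\Diamond_n)$ lie between the two middle terms, so all four constants are $mn^{1+o(1)}$. Both theorems come from a statement about Gaussians. Put $\rho_s(x)=e^{-\pi|x|^2/s^2}$ and $\rho=\rho_1$, write $\rho_s(X)=\sum_{x\in X}\rho_s(x)$, and let $\gamma$ be the probability measure with density $\rho$.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large, and let $D=\log^{12}n$. Suppose that the lattice $L\subset\R^n$ satisfies $\rho_D(L^*)\le 3/2$, and that $K$ is an origin-symmetric convex body with $\gamma(K)\ge1-n^{-3}$. Then $3K$ contains a basis of $L$.
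\end{theorem}

The hypothesis on $L$ says that its smoothing parameter $\eta_{1/2}(L)$, in the sense of \cite{MR}, is at most $1/D$. When $K$ is a ball we obtain a transference theorem for bases.

\begin{corollary}\label{cor:transfer}
For $n\ge2$, every lattice $L\subset\R^n$ satisfies $\bl(L)\lambda_1(L^*)\le Cn\log^{12}n$.
\end{corollary}

The exponent of $n$ here is optimal, since Conway and Thompson found self-dual lattices with $\lambda_1^2\ge cn$ (see \cite[Chapter II]{MH}). We have not tried to optimize the powers of $\log n$, and we do not know whether they can be removed from any of these results.

Section 2 contains the whole argument except for two lemmas, which assert that certain random choices succeed. Section 3 supplies the probability estimates behind them. The main tools are Banaszczyk's discrete Gaussian method \cite{Ban}, the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}, Esseen's small ball inequality, and a sieve for primitive sets as in Elizalde and Woods \cite{EW}.

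\section{Outline of the proof}

We assume that $n$ is large, and we set
\[\ell=\log n,\qquad D=\ell^{12},\qquad R=\ell^3\sqrt n,\qquad T=10(\ell+2).\]
A set of independent vectors of $L$ is \emph{primitive} if it extends to a basis of $L$. If $M$ is a primitive sublattice of a lattice $\Gamma$, we identify $\Gamma/M$ with the projection of $\Gamma$ orthogonal to $M$. Let $g$ be a random vector with law $\gamma$. By Anderson's inequality, $\Prob(Ag\in K)\ge\gamma(K)$ whenever $K$ is symmetric and convex and $A$ is symmetric with eigenvalues in $[0,1]$.

For a lattice $\Gamma$ of rank $k$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\rho_s(\Gamma+\xi)\le\rho_s(\Gamma)=\frac{s^k}{\det\Gamma}\,\rho_{1/s}(\Gamma^*).
\end{equation}
It follows that $\rho_{as}(\Gamma)\le a^k\rho_s(\Gamma)$ for $a\ge1$, that $\rho_s(\Gamma)\le\rho_s(M)\rho_s(\Gamma/M)$, and that $\lambda_1(\Gamma)\ge s/\rho_s(\Gamma)$. We also need the tail bound \cite[Lemma 1.5]{Ban}
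\begin{equation}\label{eq:tail}
\rho_s\big(\{x\in\Gamma:|x|>s\sqrt k\}\big)\le e^{-k}\rho_s(\Gamma).
\end{equation}
The reverse Minkowski theorem \cite{RS} states that, if $k\le n$ and every sublattice of $\Gamma$ has determinant at least $1$, then $\rho_{1/T}(\Gamma)\le3/2$. We will apply it in the following form, where the zero lattice has determinant $1$.

\begin{lemma}\label{lem:split}
Let $\Gamma\subset\R^n$ be a lattice, let $s>0$, and let $M$ be a sublattice maximizing $s^{\rk M}/\det M$. Then $M$ is primitive, $\det(\Gamma/M)\ge s^{\rk(\Gamma/M)}$, and
\[\rho_{s/T}(\Gamma/M)\le3/2,\qquad\rho_{1/(sT)}(M^*)\le3/2.\]
\end{lemma}

\begin{proof}
Primitivity is clear. A sublattice $N$ of $\Gamma/M$ has a preimage of determinant $\det M\det N$, so $\det N\ge s^{\rk N}$. If $N$ is a primitive sublattice of $M^*$, then $M\cap N^\perp$ has rank $\rk M-\rk N$ and determinant $\det M\det N$, so $\det N\ge s^{-\rk N}$. Now rescale and apply the reverse Minkowski theorem.
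\end{proof}

\begin{lemma}\label{lem:cover}
Let $\Gamma$ be a lattice with span $W$ and $\rho(\Gamma^*)\le7/4$. If $K\subset\R^n$ is symmetric and convex with $\gamma(K)>7/8$, then $W=\Gamma+2(K\cap W)$.
\end{lemma}

\begin{proof}
Project $g$ to $W$ and reduce it modulo $\Gamma$. By \eqref{eq:poisson}, the result has density at most $7/4$ with respect to the uniform probability measure on $W/\Gamma$. The image of $K\cap W$ therefore has measure greater than $1/2$, and its sum with itself is the whole torus.
\end{proof}

We now fix $L$ and $K$ as in Theorem \ref{thm:main}, and begin with a normalization.

\begin{lemma}\label{lem:normal}
It suffices to prove Theorem \ref{thm:main} with the hypothesis on $L$ replaced by $\rho_D(L^*)\le8/5$ and $\det L^*\le n^{2n}$.
\end{lemma}

\begin{proof}
Let $V$ be the span of the vectors of $L^*$ of length at most $n^2$. Consider the positive semidefinite quadratic forms $f$ such that $f(\xi)\le|\xi|^2$ for all $\xi$, with equality on $V$, and $f(\phi)\ge n^4$ for all $\phi\in L^*$ with $|\phi|>n^2$. They form a nonempty compact set, and they are all definite by Minkowski's theorem. Choose $f$ of least determinant. The vectors $\phi\in L^*$ with $f(\phi)\le n^4$ span a space $V'\supset V$. We must have $V'=\R^n$, for otherwise we could shrink $f$ slightly on the $f$-orthogonal complement of $V'$.

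Write $f(\xi)=|A\xi|^2$, with $A$ symmetric and positive definite, and replace $L$ and $K$ by $A^{-1}L$ and $A^{-1}K$. This does not decrease $\gamma(K)$. The new dual lattice $AL^*$ has determinant at most $n^{2n}$. Its vectors of length at most $D\sqrt n$ come from vectors of $L^*$ of the same length, so \eqref{eq:tail} gives $\rho_D(AL^*)\le8/5$.
\end{proof}

From now on we assume the two conditions of Lemma \ref{lem:normal}. They imply that $\lambda_1(L^*)\ge D/2$, and that the number $N(h)$ of vectors of $L^*$ of length at most $h$ satisfies
\begin{equation}\label{eq:count}
N(h)\le2e^{\pi h^2/D^2},\qquad N(h)\le C^n\Big(1+\frac{h}{D\sqrt n}\Big)^n.
\end{equation}

The idea is to grow a primitive set by adding random vectors. This is easy while many dimensions remain. The difficulty lies with the last vectors, which must be shortened by subtracting elements of the sublattice already built, and that sublattice is normally far too sparse. We make it denser by choosing each new vector extremely close to the span of the earlier ones. In dual terms, every such choice destroys most of the unwanted short vectors in the dual of the sublattice. The following definition names these vectors, and also the arithmetic coincidences that could stop the process.

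For a primitive set $S$, let $W$ be its real span, $L_S=L\cap W$ its integer span, and $L_S^*\subset W$ the dual of $L_S$. We write $\xi=\xi_W+\xi_\perp$ for the orthogonal decomposition of a vector, so that $\phi_W\in L_S^*$ whenever $\phi\in L^*$.

\begin{definition}
A vector $\psi\in L_S^*$ is \emph{inherited} if $\psi=\phi_W$ for some $\phi\in L^*$ with $|\phi|\le n$, and it is \emph{spurious} otherwise.

An \emph{obstruction} for $S$ is a pair $(\phi,m)$, with $\phi$ a primitive vector of $L^*$ and $m$ a positive integer, such that
\begin{enumerate}
\item $\phi_W\in mL_S^*$ and $|\phi_W|\le mR$, and
\item either $m\ge2$ or $|\phi_W|<|\phi|/\ell$.
\end{enumerate}
Its \emph{height} is $|\phi|$.
\end{definition}

\begin{lemma}\label{lem:low}
Suppose that $S$ has no obstruction of height at most $h$. Let $\phi\in L^*$ with $0<|\phi|\le h$, and suppose that $\phi_W$ is a real multiple of some $\psi\in L_S^*$ with $|\psi|\le R$. Then $|\phi_W|\ge|\phi|/\ell$, and $\psi$ is inherited.
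\end{lemma}

\begin{proof}
We may assume that $\phi$ is primitive. Since $(\phi,1)$ is not an obstruction, $\phi_W\ne0$. Write $\phi_W=m\psi_0$ with $\psi_0$ primitive in $L_S^*$ and $m\ge1$. Then $\psi=j\psi_0$ for a nonzero integer $j$, so $|\psi_0|\le R$. Since $(\phi,m)$ is not an obstruction, $m=1$ and $|\phi_W|\ge|\phi|/\ell$. Finally, $\psi=(j\phi)_W$ and $|j\phi|\le\ell R\le n$.
\end{proof}

\begin{definition}
Let $S\subset3K$ be a primitive set of vectors of length at most $\sqrt n$. Put $r=n-|S|$ and $H=e^{10n/r}$. For positive numbers $\lambda$ and $\tau$, the triple $(S,\lambda,\tau)$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] For each $a\in\{R,R/2,R/4,\dots\}$, there are at most $(a/\lambda)^n$ spurious vectors of length at most $a$.
\item[(G2)] Every nonzero vector of $L^*\cap W^\perp$ has length greater than $\tau$.
\item[(G3)] For each power of two $h\le\tau/H^2$, there are at most $(h/n^5)^re^{-20n}$ obstructions of height at most $h$.
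\end{enumerate}
\end{definition}

Applying (G3) to the power of two in $[H^2,2H^2)$, we see that
\begin{equation}\label{eq:nolow}
\text{if $\tau\ge H^5$, then there is no obstruction of height at most $H^2$.}
\end{equation}
The next two lemmas are proved in Section 3. Set $r_0=\lfloor n/\ell^2\rfloor$ and $\tau_0=(\ell^2\sqrt n)^{n/r_0}$.

\begin{lemma}\label{lem:start}
There is a good triple with $r=r_0$, $\lambda=\ell^2/3$ and $\tau=\tau_0$.
\end{lemma}

\begin{lemma}\label{lem:step}
Let $(S,\lambda,\tau)$ be a good triple such that
\[n^{0.93}\le r\le r_0,\qquad2\sqrt{n\ell/r}\le\lambda\le R,\qquad e^{50n}(R/\lambda)^n\le\tau^r\le n^n.\]
Let $t=\lceil r/\ell^2\rceil$. Then there is a good triple $(S',\lambda',\tau')$ with $r'=r-t$, where
\[(\lambda'/\lambda)^n=(H/n^5)^t,\qquad(3\tau'/\tau)^r=\big(\tau/(n^5H)\big)^t.\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start from Lemma \ref{lem:start}, and apply Lemma \ref{lem:step} repeatedly until $\lambda>R$. We check by induction that its hypotheses hold at every step.

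In one step,
\[\log\frac{\lambda'}{\lambda}=\frac tr\Big(10-\frac{5\ell r}{n}\Big)\ge\frac{9t}{r}\ge8\log\frac{r}{r'}.\]
Hence $\lambda\ge\frac13\ell^2(r_0/r)^8$ at all times. This gives $\lambda\ge2\sqrt{n\ell/r}$, and it gives $r\ge n^{0.93}$ as long as $\lambda\le R$. Since $r'\le(1-\ell^{-2})r$, there are at most $0.07\ell^3+1$ steps, and the values of $r$ add up to at most $r_0\ell^2\le n$.

Now put $\Lambda=r\log\tau$ and $\nu=n\log(R/\lambda)$. Initially $\Lambda\le n\ell$ and $\Lambda-\nu=n\log(\ell/3)$. In one step,
\[\Lambda'=\Big(1-\frac tr\Big)\Big[\Big(1+\frac tr\Big)\Lambda-t\log(n^5H)-r\log3\Big],\qquad\nu'=\nu-t\log(H/n^5).\]
Thus $\Lambda$ decreases, while $\Lambda-\nu$ drops by at most
\[(t/r)^2\Lambda+10t\ell+r\log3\le4n/\ell^3+10t\ell+r\log3.\]
The total drop over all steps is at most $2n$. So $\Lambda\le n\ell$ and $\Lambda-\nu\ge51n$ throughout, as required.

Consider the final triple. It has $R<\lambda\le eR$, so $\nu\ge-n$ and $\tau\ge H^5$. By (G1), every $\psi\in L_S^*$ with $|\psi|\le\sqrt n$ is inherited. By \eqref{eq:nolow} and Lemma \ref{lem:low}, such a $\psi$ equals $\phi_W$ for some $\phi\in L^*$ with $|\psi|\ge|\phi|/\ell$. Therefore \eqref{eq:tail} gives
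\[\rho(L_S^*)\le(1-e^{-|S|})^{-1}\rho_\ell(L^*)\le7/4,\]
and Lemma \ref{lem:cover} gives $W=L_S+2(K\cap W)$.

The dual of $L/L_S$ is $L^*\cap W^\perp$. By (G2), Banaszczyk's transference theorem and Mahler's lemma, $L/L_S$ has a basis $y_1,\dots,y_r$ with $|y_i|\le r^2/\tau\le1/4$. These vectors belong to $K$, because a slab of width $1/2$ has measure at most $1/2$, so that $K$ contains the ball of radius $1/4$. Lift each $y_i$ to a vector of $L$ whose component in $W$ lies in $2K$. These lifts, together with $S$, form a basis of $L$ inside $3K$.
\end{proof}

It remains to derive the other results from Theorem \ref{thm:main}. In these proofs $L$ and $K$ are again arbitrary, and small values of $n$ are covered by the classical bounds quoted in Section 1. We write $h_K$ for the support function of $K$ and $\|\cdot\|_K$ for its gauge. For symmetric $K$, the Lipschitz constant of $\|\cdot\|_K$ is at most $C\,\E\|g\|_K$, so Gaussian concentration gives
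\begin{equation}\label{eq:conc}
\gamma\big(C\sqrt\ell\;\E\|g\|_K\cdot K\big)\ge1-n^{-3}.
\end{equation}
We also use the $MM^*$ estimate: every convex body has an affine image, containing the origin in its interior, for which
\begin{equation}\label{eq:MM}
\E\|g\|_K\cdot\E h_K(g)\le Cn\ell.
\end{equation}
For symmetric bodies a linear image suffices, and this is a theorem of Pisier (see \cite{Pis}). The general case, needed only for Theorem \ref{thm:flat}, is due to Bizeul \cite{Biz}. The earlier estimate of Bizeul and Klartag \cite{BK} would give Theorem \ref{thm:flat} with $\log^{16}n$.

\begin{proof}[Proof of Corollary \ref{cor:transfer}]
Scale $L$ so that $\lambda_1(L^*)=2D\sqrt n$. Then $\rho_D(L^*)\le3/2$ by \eqref{eq:tail}, and we may take $K$ to be the ball of radius $\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
We halve the dimension, following Reis and Rothvoss \cite{RR}. Assume that $\mu(L,K)=1$. After applying a linear map to both $L$ and $K$, we have $\E\|g\|_K=1$ and $\E h_K(g)\le Cn\ell$.

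The function $u\mapsto\max_M(u\rk M-\log\det M)$, where $M$ runs over the sublattices of $L$, is convex and piecewise linear, and its slope increases from $0$ to $n$. So for some $s=e^u$, Lemma \ref{lem:split} applies both to a sublattice $M$ of rank at least $n/2$ and to a sublattice $M'$ of rank at most $n/2$. Let $P$ be the projection orthogonal to $M'$, and let $d\ge n/2$ be its rank. The translates of $PK$ by $PL$ cover the range of $P$, so by Urysohn's inequality
\[s\le\det(PL)^{1/d}\le\vol_d(PK)^{1/d}\le C\,\E h_K(g)/d\le C\ell.\]

Let $W$ be the span of $M$. Since $\rho_{1/(sT)}(M^*)\le3/2$, we can apply Theorem \ref{thm:main} and Lemma \ref{lem:cover} to the lattice $M/(sTD)$ and the body $C\sqrt\ell\,(K\cap W)$, using \eqref{eq:conc}. They show that $C\ell^{14.5}K$ contains a basis of $M$, and that $W=M+C\ell^{14.5}(K\cap W)$.

Let $f(n)$ be the supremum of $\bl/\mu$ in dimensions at most $n$. The lattice $L/M$ has rank at most $n/2$, and its covering radius for the projection of $K$ is at most $1$. So it has a basis in the projection of $f(n/2)K$, and this basis lifts to vectors of $L$ in $(f(n/2)+C\ell^{14.5})K$. Hence $f(n)\le f(n/2)+C\ell^{14.5}$, and $f(n)\le C\ell^{15.5}$.
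\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
For the lower bound, take a self-dual lattice with $\lambda_1^2\ge cn$. A ball of diameter $m\lambda_1/2$ has width $m\lambda_1^2/2$ with respect to this lattice, and it contains no translate of a segment $[0,mb]$ with $b$ a nonzero lattice vector.

For the upper bound we use \eqref{eq:MM} as in \cite{BLPS}. Let $K$ have lattice width $w$. Apply an affine map so that \eqref{eq:MM} holds; it sends $\Z^n$ to a translate $L+y$ of a lattice $L$. Let $K_0=K\cap-K$. Since $\E\|g\|_{K_0}\le2\,\E\|g\|_K$, we can choose the scale so that
\[\gamma\big(K_0/(5m)\big)\ge1-n^{-3}\qquad\text{and}\qquad\E h_K(g)\le Cmn\ell^{3/2}.\]
Let $U=\{\xi:h_K(\xi)+h_K(-\xi)<w/2\}$. If $w\ge Cmn\ell^{14}$, then $\gamma(U/D)\ge2/3$ by Markov's inequality. The sets $\phi+U$ with $\phi\in L^*$ are disjoint, and the symmetry of $U$ gives $\gamma((\phi+U)/D)\ge\rho_D(\phi)\gamma(U/D)$. Summing over $\phi$, we get $\rho_D(L^*)\le3/2$.

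Theorem \ref{thm:main} now provides a basis $b_1,\dots,b_n$ of $L$ in $\frac3{5m}K_0$, and Lemma \ref{lem:cover} provides a point $v\in L+y$ in $\frac2{5m}K_0$. All the points $v\pm mb_i$ lie in $K$.
\end{proof}

\section{Probability Estimates}

We still have to prove Lemmas \ref{lem:start} and \ref{lem:step}. We return to the lattice $L$ and body $K$ of Lemma \ref{lem:normal}, and first describe the random vectors that both proofs use. ``With high probability'' means with probability tending to $1$ as $n\to\infty$, uniformly in all other data.

Call a symmetric matrix $A$ \emph{admissible} if its eigenvalues lie in $(0,1]$ and $\rho_{\ell^3}(AL^*)\le3$. In that case $\lambda_1(AL^*)\ge\ell^3/3$. An \emph{$A$-sample} is a random vector $x\in L$, chosen with probability proportional to $\rho(A^{-1}x)$. By Poisson summation its characteristic function is
\[\chi(\xi)=\E\,e^{2\pi i\ip{\xi}{x}}=\frac{\rho(A(L^*+\xi))}{\rho(AL^*)}\in(0,1].\]
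Since $\rho(y)=e^{-3\pi|y|^2/4}\rho_2(y)$, it follows from \eqref{eq:poisson} that
\begin{equation}\label{eq:chi}
\chi(\xi)\le3\exp\big(-2\dist(A\xi,AL^*)^2\big).
\end{equation}

For $\phi\in L^*$, $\eta\in\R^n$ and a function $F$ with integrable Fourier transform, we have
\begin{equation}\label{eq:fourier}
\E\big[1_{m\mid\ip{\phi}{x}}F(\ip{\eta}{x})\big]=\frac1m\sum_{j=0}^{m-1}\int\widehat F(s)\,\chi\Big(\frac{j\phi}{m}+s\eta\Big)\,ds.
\end{equation}
Take $F(u)=2\big(\sin(\frac{\pi u}{4w})/\frac{\pi u}{4w}\big)^2$. Then $F\ge1$ on $[-w,w]$, and $\widehat F$ is supported on $|s|\le1/(4w)$, where $0\le\widehat F\le8w$. Using this $F$ and its periodization, we obtain the Esseen inequalities
\begin{align}
\Prob\big(m\mid\ip{\phi}{x},\ |\ip{\eta}{x}|\le w\big)&\le\frac{8w}{m}\sum_{j=0}^{m-1}\int_{|s|\le1/(4w)}\chi\Big(\frac{j\phi}{m}+s\eta\Big)\,ds,\label{eq:E1}\\
\Prob\big(\dist(\ip{\eta}{x},\Z)\le w\big)&\le8w\sum_{|j|\le1/(4w)}\chi(j\eta).\label{eq:E2}
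\end{align}

The next lemma shows that samples are short and preserve primitivity. For primitivity we argue as in \cite{EW}: vectors are added one at a time, each step requires certain integer linear forms to be coprime, and a bound on the size of these forms limits the primes to be sieved.

\begin{lemma}\label{lem:sample}
Let $S$ be a primitive set of vectors of length at most $\sqrt n$. Let $A$ be admissible, and let $x_1,\dots,x_t$ be independent $A$-samples, where $|S|+t\le n-n^{0.9}$. With high probability, $S$ together with $x_1,\dots,x_t$ is a primitive set of size $|S|+t$, and every $x_i$ satisfies $x_i\in3K$ and $|A^{-1}x_i|\le\sqrt n$.
\end{lemma}

\begin{proof}
It suffices to show that a single sample $x$ fails with probability $O(n^{-3})$. Put $\Gamma=A^{-1}L$. By \eqref{eq:tail}, $|A^{-1}x|\le\sqrt n$ except with probability $e^{-n}$.

\claim{1}{$\Prob(x\notin3K)\le4n^{-3}$.}

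We add continuous noise, as in \cite{Reg}. For $g$ independent of $x$, the density of $A^{-1}x+g$ at $y$ is
\[\rho_{\sqrt2}(y)\,\frac{\rho_{1/\sqrt2}(\Gamma-y/2)}{\rho(\Gamma)}\le3\cdot2^{-n/2}\rho_{\sqrt2}(y),\]
by \eqref{eq:poisson}. This is three times the density of $\sqrt2g$. Thus $x+Ag\in\sqrt2K$ and $Ag\in K$, except with probability $4n^{-3}$.

\claim{2}{If $p$ is prime and $L/L'\cong(\Z/p)^s$, then $\Prob(x\in L')\le7\cdot2^{-s}$.}

Let $\Theta=(A^{-1}L')^*$, so that $\Theta/\Gamma^*\cong(\Z/p)^s$. By \eqref{eq:poisson}, the probability is at most $p^{-s}\rho(\Theta)$. Choose $M\subset\Theta$ maximizing $T^{\rk M}/\det M$, and let $d$ be its rank. Lemma \ref{lem:split} and \eqref{eq:poisson} give
\[\rho(\Theta)\le\frac32\rho(M)\le\frac32\rho_{T^2}(M)\le\frac94\frac{T^{2d}}{\det M}\le\frac94\Big(\frac{T^2}{\ell^3}\Big)^d\rho_{\ell^3}(M).\]
The lattice $M$ meets at most $p^{\min(d,s)}$ cosets of $\Gamma^*$, so $\rho_{\ell^3}(M)\le3p^{\min(d,s)}$. Since $T^2\le\ell^3/2$, the claim follows.

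\claim{3}{If $r=n-|S|\ge n^{0.9}$, then $x$ extends $S$ to a larger primitive set, except with probability $O(n^{-3})$.}

The extension fails exactly when $x\in L_S+pL$ for some prime $p$. The lattice $L^*\cap W^\perp$ has rank $r$, minimum at least $1$, and determinant $\det L_S\det L^*\le n^{5n/2}$. By Minkowski's second theorem it contains $s=\lceil r/2\rceil$ independent vectors $q_1,\dots,q_s$ of length at most $n^{6n/r}$. By Claim 2 with $p=2$, the integers $\ip{q_i}{x}$ all vanish with probability at most $7\cdot2^{-s}$. If they do not all vanish and $|x|\le\sqrt n$, then $p\le n^{7n/r}$, because $p$ divides each of them. By Claim 2 again, these primes contribute at most $7n^{7n/r}2^{-r}$. All of these bounds are $O(n^{-3})$.
\end{proof}

Apart from the first batch, our vectors will be sampled close to the span of the current set. We record the effect of such a batch.

\begin{lemma}\label{lem:near}
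Let $H\ge n^5$, and let $S$ be a primitive set with no obstruction of height at most $H^2$. Then the map $A\xi=\xi_W+\xi_\perp/H$ is admissible. Suppose that $S'=S\cup\{x_1,\dots,x_t\}$ is primitive and that $|A^{-1}x_i|\le\sqrt n$ for all $i$. Then the following hold.
\begin{enumerate}
\item The map $\psi'\mapsto\psi=\psi'_W$, from the vectors of $L_{S'}^*$ of length at most $R$ to $L_S^*$, is injective. It sends spurious vectors to spurious vectors, and $\dist(\ip{\psi}{x_i},\Z)\le n^2/H$ for all $i$.
\item Every obstruction $(\phi,m)$ for $S'$ is an obstruction for $S$. It satisfies $m\mid\ip{\phi}{x_i}$ and $|\ip{\phi_\perp}{x_i}|\le mn^2/H$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\phi\in L^*$ and $|A\phi|\le R$, then $|\phi|\le H^2$ and $|\phi_W|\le R$. So $|A\phi|\ge|\phi|/\ell$ by Lemma \ref{lem:low}. By \eqref{eq:tail}, we get $\rho_{\ell^3}(AL^*)\le(1-e^{-n})^{-1}\rho_{\ell^4}(L^*)\le3$.

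Let $W'$ be the span of $S'$. The vectors $(x_i)_\perp$ lie in $W'$ and have length at most $\sqrt n/H$. If $\eta\in L_{S'}^*$ and $|\eta|\le2n$, then $\ip{\eta_W}{x_i}$ is therefore within $n^2/H$ of the integer $\ip{\eta}{x_i}$. In particular, $\eta_W=0$ forces $\eta=0$. This proves the inequality in (1), as well as injectivity. If $\psi=\phi_W$ with $\phi\in L^*$ and $|\phi|\le n$, then taking $\eta=\psi'-\phi_{W'}$ shows that $\psi'$ is inherited.

The first two assertions of (2) are immediate from the definition. For the last, use $\ip{\phi_\perp}{x_i}=\ip{\phi_{W'}}{(x_i)_\perp}$ and $|\phi_{W'}|\le mR$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:start}]
Put
\[t_0=\lfloor r_0/\ell\rfloor,\quad k=n-r_0-t_0,\quad\sigma=\ell^{-5},\quad\theta=\ell^2/6,\quad\epsilon=3e^{-2\theta^2}.\]
Note that $\tau_0\le e^{\ell^3}$, so that $\epsilon\le1/(n\tau_0)$, and that $\tau_0^{t_0+1}\le e^n$.

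The matrix $\sigma I$ is admissible. Let $S=\{b_1,\dots,b_k\}$ consist of independent $\sigma I$-samples, and let $B$ be the $k\times n$ matrix with rows $b_i$. With high probability, the conclusion of Lemma \ref{lem:sample} holds and
\begin{equation}\label{eq:norm}
\|B\|\le3\sigma\sqrt n.
\end{equation}
Indeed, \eqref{eq:poisson} gives $\E\,e^{2\pi\ip{\xi}{b_i}}\le e^{\pi\sigma^2|\xi|^2}$, so $\Prob(\ip{u}{Bv}>\frac32\sigma\sqrt n)\le e^{-9\pi n/4}$ for unit vectors $u$ and $v$. A union bound over two $\frac14$-nets, each of size at most $9^n$, gives \eqref{eq:norm}. In Claims 1--3 we only count outcomes in which these events hold. We will often use that a ball of radius $a\sqrt n$, with $a\ge1$, contains at most $(Ca)^n$ points of $\Z^k$.

\claim{1}{With high probability, there are no $\phi\in L^*$ and $z\in\Z^k$ with $0<|\phi|\le n\tau_0$, $0<|z|\le\ell^2\sqrt n$ and $B\phi\in\R z$. In particular, $B\phi\ne0$ for all such $\phi$.}

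Say that a nonzero $\phi\in L^*$ \emph{hits} $z$ if $\dist(B\phi,\R z)\le\ell^2\sqrt n$. Say that $\phi$ is \emph{regular} if no point $s\phi$ with $|s|\le1/2$ is within $\theta/\sigma$ of a nonzero point of $L^*$. (This is a version of the least common denominator of \cite{RV}.) If $\phi$ hits $z$ and is not regular, write that nonzero point as $\phi'=s\phi+e$, with $|e|\le\theta/\sigma$. Then $\phi'$ hits $z$, because $|Be|\le\frac12\ell^2\sqrt n$. It is also shorter than $\phi$, because $|\phi|\ge D/2$. So a shortest vector hitting $z$ is regular.

If $\phi$ is regular and $|\phi|\le n\tau_0$, then by \eqref{eq:chi} every integer $a$ satisfies
\[\Prob(\ip{\phi}{b_i}=a)\le\int_{-1/2}^{1/2}\chi(s\phi)\,ds\le\frac{C}{\sigma|\phi|}+\epsilon\le\frac{C\ell^5}{|\phi|}.\]
Suppose that $h/2<|\phi|\le h$. There are at most $(C\ell^2)^n$ choices of $z$. For each of them, \eqref{eq:norm} leaves at most $h(C\ell^2)^n$ values of $B\phi\in\Z^k$ for which $\phi$ hits $z$. The probability that some regular $\phi$ in this shell hits some $z$ is therefore at most
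\[N(h)\,h^{1-k}(C\ell^9)^n.\]
We now use \eqref{eq:count}. For $D/2\le h\le D\sqrt n$, this is at most $(C/\ell^3)^n$. For $D\sqrt n\le h\le2n\tau_0$, it is at most
\[h^{r_0+t_0+1}\big(C/(\ell^3\sqrt n)\big)^n\le(C/\ell)^n.\]
Summing over $O(\ell^3)$ dyadic shells proves the claim.

\claim{2}{With high probability, $S$ has no obstruction of height less than $h_*=D\sqrt n/100$.}

By \eqref{eq:count}, there are at most $e^{n/1000}$ primitive vectors $\phi$ to consider. Suppose first that $(\phi,m)$ is an obstruction with $m\ge2$. Since $B\phi\ne0$, some prime $p\le n^2$ divides every $\ip{\phi}{b_i}$. The multiples of $\phi/p$ form a nontrivial subgroup of $\R^n/L^*$, so one of them, say $\xi$, has distance at least $\lambda_1(L^*)/4$ from $L^*$. Now $\ip{\xi}{b_i}$ is an integer whenever $p\mid\ip{\phi}{b_i}$, so this event has probability at most $(1+\chi(\xi))/2\le3/4$. The total contribution is at most $n^2e^{n/1000}(3/4)^k$.

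If $m=1$, then $|B\phi|\le3\sigma\sqrt n|\phi|/\ell$. So at least $k/2$ of the numbers $|\ip{\phi}{b_i}|$ are at most $w=5\sigma|\phi|/\ell$. For $|s|\le1/(4w)$, the point of $L^*$ nearest to $s\phi$ is $0$. By \eqref{eq:chi} and \eqref{eq:E1}, each of these events has probability at most $Cw/(\sigma|\phi|)\le C/\ell$. The total contribution is at most $e^{n/1000}2^k(C/\ell)^{k/2}$. Both contributions tend to zero.

\claim{3}{With high probability, for every power of two $h\le\tau_0$, the set $S$ has at most $h^{r_0}\ell^{-n}$ obstructions of height at most $h$.}

Assume the conclusions of Claims 1 and 2, and put $w=3\sigma R$. If $(\phi,m)$ is an obstruction of height at most $\tau_0$, then $z=B\phi/m$ is a nonzero integer vector with $|z|\le w\sqrt n$. In particular, $m\le\sqrt n|\phi|$. Such an obstruction also has the following property, which does not refer to $B$:
\begin{equation}\label{eq:nonres}
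\begin{gathered}
\text{if }0\le j<m,\ \ |s|\le\theta/w,\ \ \phi'\in L^*\text{ and }|\phi'-(j+s)\phi/m|\le\theta/\sigma,\\
\text{then }j=0\text{ and }\phi'=0.
\end{gathered}
\end{equation}
To see this, write $\phi'=(j+s)\phi/m+e$, and let $\phi''=m\phi'-j\phi=s\phi+me$. Then $|\phi''|\le n\tau_0$ and $B\phi''=mz'$, where $z'=B\phi'-jz=sz+Be$ is an integer vector of length at most $4\theta\sqrt n$. Claim 1 forces $\phi''=0$, and \eqref{eq:nonres} follows because $\phi$ is primitive.

Now fix a pair $(\phi,m)$ satisfying \eqref{eq:nonres}, with $|\phi|\le\tau_0$. Apply \eqref{eq:fourier} with $\eta=\phi/m$ and $F=\rho_w$, so that $\widehat F(s)=w\rho(ws)$. The range $|s|>\theta/w$ contributes at most $\epsilon$. In the remaining range, \eqref{eq:chi} and \eqref{eq:nonres} bound $\chi$ by $\epsilon$ if $j\ne0$, and by $\epsilon+3e^{-2\sigma^2s^2|\phi|^2/m^2}$ if $j=0$. Hence
\[\E\big[1_{m\mid\ip{\phi}{b_i}}\,\rho_w(\ip{\phi}{b_i}/m)\big]\le\frac{Cw}{\sigma|\phi|}+2\epsilon\le\frac{CR}{|\phi|}.\]
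Since $\rho_w(z)\ge e^{-\pi n}$, the pair is an obstruction with probability at most $e^{\pi n}(CR/|\phi|)^k$. For $h_*\le h\le\tau_0$, the expected number of obstructions with $h/2<|\phi|\le h$ is thus at most
\[\sqrt n\,h\,N(h)\,e^{\pi n}(CR/h)^k\le h^{r_0+t_0+1}\Big(\frac{CR}{D\sqrt n}\Big)^n\le h^{r_0}(C/\ell^9)^n.\]
Sum over dyadic shells and apply Markov's inequality to obtain the claim.

\medskip
Fix a set $S$ for which all of the above holds, and let $H=e^{10n/r_0}$. Since $n^{5r_0}=e^{o(n)}$, we have $h^{r_0}\ell^{-n}\le(h/n^5)^{r_0}e^{-20n}$. As in \eqref{eq:nolow}, $S$ has no obstruction of height at most $H^2$. Let $A$ be as in Lemma \ref{lem:near}, and form $S'$ by adding $t_0$ independent $A$-samples to $S$.

\claim{4}{With high probability, $L_{S'}^*$ has no nonzero vector of length at most $\ell^2$.}

By Lemma \ref{lem:near}, such a vector would give a nonzero $\psi\in L_S^*$ with $|\psi|\le\ell^2$ and $\dist(\ip{\psi}{x},\Z)\le n^2/H$ for every new sample $x$. The integer vector $B\psi$ determines $\psi$, and its $1$-norm is at most $|B\psi|^2\le9n/\ell^6$. So there are at most $(2n+1)^{9n/\ell^6}\le e^{Cn/\ell^5}$ candidates for $\psi$.

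Each candidate has $|\psi|\ge1/\sqrt n$, so there is a positive integer $j\le n$ with $\ell^2\le|j\psi|\le2\ell^2$. Then $\chi(j\psi)\le3e^{-2\ell^4}$ by \eqref{eq:chi}. If $\dist(\ip{\psi}{x},\Z)\le n^2/H$, then $\cos(2\pi\ip{j\psi}{x})\ge1/2$, so this event has probability at most $\frac23(1+\chi(j\psi))\le\frac34$. Finally, $e^{Cn/\ell^5}(3/4)^{t_0}\to0$.

\medskip
Choose $S'$ satisfying Claim 4 and the conclusion of Lemma \ref{lem:sample}. By a packing argument, $L_{S'}^*$ has at most $(3a/\ell^2)^n$ nonzero vectors of length at most $a$, which gives (G1). Claim 1 gives (G2). Claim 3 and Lemma \ref{lem:near}(2) give (G3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
The hypotheses give $\tau\ge H^5$ and $H\ge e^{10\ell^2}$. By \eqref{eq:nolow}, $S$ has no obstruction of height at most $H^2$. Let $A$ be as in Lemma \ref{lem:near}, and form $S'$ by adding $t$ independent $A$-samples to $S$. With high probability the conclusion of Lemma \ref{lem:sample} holds.

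The key point is that, for the frequencies we need, $\chi$ can only be large near a dual vector with \emph{exactly} the right component in $W$.

\claim{1}{If $\xi_W\in L_S^*$ and $\chi(\xi)>1/\tau$, then there is $\phi'\in L^*$ with $\phi'_W=\xi_W$ and $|\phi'-\xi|\le nH$.}

Put $\theta=\sqrt{n\ell/r}$. Then $\tau\le e^{\theta^2}$, so $3e^{-2\theta^2}\le1/\tau$. By \eqref{eq:chi}, some $\phi_1\in L^*$ has $|A(\xi-\phi_1)|\le\theta$. The vector $(\xi-\phi_1)_W$ lies in $L_S^*$ and has length at most $\theta\le\lambda/2$. Apply (G1) with the value of $a$ in $[\lambda/2,\lambda)$. It shows that this vector is inherited, say equal to $(\phi_2)_W$ with $|\phi_2|\le n$. Take $\phi'=\phi_1+\phi_2$, for which $|\phi'-\xi|\le\theta H+n\le nH$.

\medskip
In the next three claims, $x$ denotes one $A$-sample.

\claim{2a}{If $\psi$ is spurious and $|\psi|\le R$, then $\dist(\ip{\psi}{x},\Z)\le n^2/H$ with probability at most $n^4/H$.}

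Apply \eqref{eq:E2} with $w=n^2/H$. Suppose that $\chi(j\psi)>1/\tau$ for some $0<|j|\le1/(4w)$. Claim 1 gives $\phi'\in L^*$ with $\phi'_W=j\psi$ and $|\phi'|\le|j|R+nH\le H^2$. Then $\psi$ is inherited by Lemma \ref{lem:low}, a contradiction. So the probability is at most $8w+4/\tau\le n^4/H$.

\claim{2b}{If $q\in L^*\cap W^\perp$ is nonzero, then $\ip{q}{x}=0$ with probability at most $n^4H/\tau$.}

Apply \eqref{eq:E1} with $m=1$, $\eta=q$ and $w=|q|/(2\tau)$, so that $|sq|\le\tau/2$ in the integral. If $\chi(sq)>1/\tau$, then the vector $\phi'$ of Claim 1 lies in $W^\perp$ and has length at most $\tau/2+nH\le\tau$. By (G2) it is zero, so $|sq|\le nH$. The probability is therefore at most $16wnH/|q|+4/\tau\le n^4H/\tau$.

\claim{2c}{Let $(\phi,m)$ be an obstruction of height at most $\tau/H^2$. With probability at most $n^4/|\phi|$, we have both $m\mid\ip{\phi}{x}$ and $|\ip{\phi_\perp}{x}|\le mn^2/H$.}

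By (G2), $\phi_W\ne0$. So some $\ip{\phi}{b}$ with $b\in S$ is a nonzero multiple of $m$, and $m\le\sqrt n|\phi|$. Apply \eqref{eq:E1} with $\eta=\phi_\perp$ and $w=mn^2/H$. Each frequency $\xi=j\phi/m+s\phi_\perp$ has $\xi_W\in L_S^*$. Suppose that $\chi(\xi)>1/\tau$, and take $\phi'$ from Claim 1. The vector
\[q=m\phi'-j\phi=m(\phi'-\xi)+ms\phi_\perp\]
lies in $L^*\cap W^\perp$, and $|q|\le mnH+H|\phi|\le H^2|\phi|\le\tau$. So $q=0$ by (G2). As $\phi$ is primitive, it follows that $j=0$ and $\phi'=0$, and hence $|s\phi_\perp|\le nH$. The probability is therefore at most
\[\frac{8w}{m}\min\Big(\frac{2nH}{|\phi_\perp|},\frac1{2w}\Big)+\frac4\tau=\min\Big(\frac{16n^3}{|\phi_\perp|},\frac4m\Big)+\frac4\tau.\]
Since $|\phi|\le|\phi_\perp|+mR$, this is at most $n^4/|\phi|$.

\claim{3}{With high probability, $(S',\lambda',\tau')$ satisfies (G1) and (G2), and it satisfies the bound in (G3) for every power of two $h\le\tau/H^2$.}

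We count the objects that satisfy the conditions of Claims 2a--2c for all $t$ samples. By Lemma \ref{lem:near}, these counts bound the corresponding counts for $S'$.

For spurious vectors of length at most $a$, the expected count is at most
\[(a/\lambda)^n(n^4/H)^t=n^{-t}(a/\lambda')^n.\]
Only the $O(\ell)$ values $a\ge\lambda$ matter, since the count is zero for the others.

Condition (G2) is automatic if $\tau'\le\tau$. Otherwise $L^*\cap W^\perp$ has at most $(3\tau'/\tau)^r$ vectors of length at most $\tau'$, by packing. The expected number of nonzero ones that are orthogonal to all the samples is at most
\[(3\tau'/\tau)^r(n^4H/\tau)^t=n^{-t}.\]

For obstructions of height at most $h\le\tau/H^2$, we sum over the shells $h_1/2<|\phi|\le h_1$, where $h_1\le h$ is a power of two. The expected count is at most
\[\sum_{h_1}(h_1/n^5)^re^{-20n}(2n^4/h_1)^t\le2(2/n)^t(h/n^5)^{r'}e^{-20n}.\]
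There are at most $n$ values of $h$, so Markov's inequality proves the claim.

\medskip
Fix $S'$ satisfying Claim 3 and the conclusion of Lemma \ref{lem:sample}. Let $W'$ be its span, and let $H'=e^{10n/r'}$. The remaining range of (G3) needs no randomness.

\claim{4}{The bound in (G3) holds for $S'$ when $\tau/H^2<h\le\tau'/H'^2$.}

Let $(\phi,m)$ be an obstruction for $S'$ of height at most $h$, and put $\psi=\phi_{W'}/m$. By (G2) for $S'$, we have $\psi\ne0$ and $m\le\sqrt n\,h$, and the pair $(m,\psi)$ determines $\phi$. Moreover, $\psi$ is spurious. Indeed, suppose that $\psi=(\phi_2)_{W'}$ with $\phi_2\in L^*$ and $|\phi_2|\le n$. Then $\phi-m\phi_2$ is orthogonal to $W'$ and has length at most $n^2h\le\tau'$, so it vanishes. This forces $m=1$ and $|\phi|\le n$, whereas $S$ has no obstruction of such low height.

By (G1) for $S'$, the number of obstructions is thus at most $\sqrt n\,h(R/\lambda')^n\le\sqrt n\,h(R/\lambda)^n$. On the other hand, $t+1\le2r/\ell^2$ and $\tau^r\le n^n$, so
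\[h^{r'-1}\ge(\tau/H^2)^{r-t-1}\ge\tau^re^{-21n}\ge e^{29n}(R/\lambda)^n.\]
Since $\sqrt n\,n^{5r'}\le e^n$, the number of obstructions is at most $(h/n^5)^{r'}e^{-20n}$.

\medskip
Claims 3 and 4 together show that $(S',\lambda',\tau')$ is good.
\end{proof}

Lemmas \ref{lem:start} and \ref{lem:step} were the only statements assumed in Section 2, so Theorems \ref{thm:cover}, \ref{thm:flat} and \ref{thm:main} and Corollary \ref{cor:transfer} are now proved.

\end{document}
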